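\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Frob}{\mathit{Frob}}
\newcommand{\Com}{\mathit{Com}}
\newcommand{\Real}{\mathit{Real}}
\newcommand{\End}{\mathit{End}}
\newcommand{\Cyc}{\mathit{Cyc}}
\newcommand{\Cl}{\mathit{Cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The realization space of Poincar\'e duality}
\author{Claude}
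\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homotopy Frobenius structures on cochains which realize Poincar\'e duality and extend the $E_\infty$-structure. Over the integers and in positive characteristic there is none, for any closed oriented manifold of positive dimension. In characteristic zero there is one for every Poincar\'e duality space of dimension $d\geq3$, and it is unique up to homotopy exactly when $d\geq4$ and the first Betti number vanishes. For $d\geq4$ we describe all equivalence classes by class functions on the fundamental group, and for rational homology $3$-spheres by Jacobi diagrams. We express the higher homotopy groups of the realization space as graph homology. For simply connected spaces and in degrees at most $d-4$, they are given by the dihedral homology of the free loop space.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

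\subsection*{Motivations}

The cohomology of a closed oriented manifold is a commutative Frobenius algebra. Its product lifts canonically to an $E_\infty$-structure on cochains. One would like to extend this lift to the whole Frobenius structure, coherently in every genus. The problem goes back to Sullivan and Wilson \cite{Wil}, and an explicit notion of homotopy Frobenius algebra was given in \cite{CMW}. Yalin \cite{Yal} assembled the solutions into a Kan complex, the relative realization space. In Section 5 of that paper he asks how many solutions extend the given $E_\infty$-structure, and records the expectation that their higher operations contain geometric information.

Several existence results are known in characteristic zero. Lambrechts and Stanley \cite{LS} construct strict Frobenius models of simply connected manifolds. H\'ajek \cite{Haj} proves that two such models map quasi-isomorphically into a third one, by maps which preserve the product and the trace but in general not the coproduct. Johnson-Freyd \cite{JF} found an obstruction to quasilocal structures on the real line.

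The closest work to ours is that of Naef and Willwacher \cite{NW}. They construct a natural homotopy involutive Frobenius structure on the rational cohomology of a parallelized manifold of dimension at least two, and show that it is equivalent to the rational homotopy type of its module of configuration spaces. They also give a model of the unital involutive Frobenius properad by undirected graphs, and relate its algebras to the graph complexes of \cite{Wi2}.

Over an arbitrary ring, the cochains of an oriented Poincar\'e duality space carry a weaker structure, that of an $E_\infty$-Frobenius algebra. By a theorem of Barkan and Steinebrunner this amounts to an action of graph cobordisms, see \cite{Bia,Ste}. It does not include the higher genus homotopies which are part of a homotopy Frobenius structure.

Three questions remain. Does a realization exist without a parallelization or a connectivity assumption? How many are there? What happens outside characteristic zero? We answer them here.

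\subsection*{Results in characteristic zero}

By a \emph{Poincar\'e duality space} of dimension $d$ we mean a path connected space $X$ with finitely generated fundamental group, together with a class $[X]\in H_d(X;\K)$, such that $H^*(X;\K)$ is finite dimensional and the pairing $\langle a\cup b,[X]\rangle$ is non-degenerate. We write $\Real(X)$ for the space of unital and counital homotopy Frobenius structures on $C^*(X;\K)$ which extend the $E_\infty$-structure and induce the counit $\langle-,[X]\rangle$ (Definition \ref{def:real}).

A function $\varphi:\pi\to\K$ on a group is \emph{polynomial} if its linear extension to $\K[\pi]$ kills a power of the augmentation ideal. Consider the polynomial class functions such that
\[
\varphi(1)=0,\qquad \varphi(\gamma^{-1})=(-1)^{d+1}\varphi(\gamma).
\]
Let $\Cl_d(\pi)$ be the quotient of this vector space by the subspace of those $\varphi$ which are homomorphisms. Let $\mathcal{A}_g$ be the space of Jacobi diagrams with $g$ loops. It is spanned by the connected trivalent graphs of first Betti number $g$ with a cyclic order at each vertex, modulo the AS and IHX relations.

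\begin{thm}\label{thm:A}
Let $\K$ have characteristic zero and let $X$ be a Poincar\'e duality space of dimension $d\geq3$.

(1) The space $\Real(X)$ is not empty.

(2) If $d\geq4$, then $\pi_0\Real(X)$ is an affine space over the dual $\Cl_d(\pi_1X)^\vee$.

(3) If $d=3$ and $b_1(X)=0$, then $\pi_0\Real(X)\cong\prod_{g\geq2}\mathcal{A}_g$.

(4) The space $\Real(X)$ is connected if and only if $d\geq4$ and $b_1(X)=0$. In all other cases it has infinitely many components.
\end{thm}

No manifold structure and no nilpotence is assumed. To state the result on higher homotopy groups, let $LX$ be the free loop space. Let $H_k^{\pm}$ be the eigenspaces of loop reversal on the reduced equivariant homology $H_k^{S^1}(LX,*;\K)$.

\begin{thm}\label{thm:B}
Let $\K$ have characteristic zero and let $X$ be a Poincar\'e duality space of dimension $d\geq1$.

(1) For every base point $Z$ and every $k\geq1$,
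\[
\pi_k(\Real(X),Z)\cong H^k(W_{\geq1},\partial_Z)^\vee .
\]
Here $W_{\geq1}$ is spanned by the connected graphs with at least one cycle, whose vertices are labelled by a Sullivan model of $X$. The differential $\partial_Z$ is defined in Section \ref{sec:proofs}.

(2) If $X$ is simply connected and $1\leq k\leq d-4$, then
\[
\begin{aligned}
\pi_k\Real(X)&\cong H_k^+ &&\text{for $d$ odd},\\
\pi_k\Real(X)\oplus H_{k+1}(X;\K)&\cong H_k^- &&\text{for $d$ even}.
\end{aligned}
\]

(3) If $d\geq4$, $r\geq1$ and $H^i(X;\K)=0$ for $0<i\leq r$, then $\Real(X)$ is $\min(2r-1,d-4)$-connected.
\end{thm}

The proofs rest on a small cofibrant resolution of the Frobenius prop relative to the strict commutative operad (Theorem \ref{thm:res}). It shows that a homotopy Frobenius structure on a commutative dg algebra is the same as a partition function, that is, a system of Feynman weights satisfying a Stokes formula. We then filter by loop order. Trees contribute a contractible space, one-loop graphs contribute dihedral homology, and graphs with $g\geq2$ loops contribute only in degrees at least $(d-3)(g-1)$.

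The graph differential is the one of Campos--Willwacher \cite{CW} and Idrissi \cite{Idr}. The degree count which discards loops for simply connected manifolds is also theirs, and the removal of vertices of low valence follows \cite{Kon,Wi1}. Theorem \ref{thm:res} is a non-involutive and counital counterpart of the graph model of \cite{NW}, with an independent proof. A genus filtration for general modular operads is developed in \cite{Ste}.

\subsection*{Results in positive characteristic}

Here the realization problem has no solution.

\begin{thm}\label{thm:C}
Let $R$ be $\Z$ or a field of positive characteristic, and let $M$ be a closed connected oriented manifold of positive dimension. There is no homotopy Frobenius structure on $C^*(M;R)$ which extends its $E_\infty$-structure.
\end{thm}

The obstruction in characteristic $p$ lies in genus $p-1$ and comes from the relation $P^0=\id$ between Steenrod operations. It does not depend on the chosen resolution, and it persists if one drops the unit and the counit (Theorem \ref{thm:nogo}). No locality or naturality is required of the structure.

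\subsection*{Applications to manifolds}

In characteristic zero we obtain the following.
\begin{itemize}
\item The spheres $S^n$ for $n\geq4$, the spaces $\mathbb{C}P^n$ for $n\geq2$ and $\mathbb{C}P^2\sharp\,\mathbb{C}P^2$ each have exactly one realization. The sphere $S^3$ has infinitely many.
\item For $d\geq4$, homotopy Frobenius algebras with simply connected cohomology are classified by their oriented commutative homotopy type, and each is equivalent to a strict one. Both statements fail for tori.
\item For a closed simply connected smooth $d$-manifold $M$ and $1\leq k\leq d-4$, the group $\pi_k\Real(M)$ has the rank of an eigenspace of $\pi_{k-1}$ of the stable pseudoisotopy space of $M$, up to the Borel classes.
\end{itemize}
Thus, for such $M$ with $d\geq4$, a single realization carries no more information than the oriented rational homotopy type, whereas families of realizations are counted by the same groups as pseudoisotopies.

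\begin{rem}
The last comparison is an equality of dimensions, and we do not construct a map inducing it. We also give no closed formula for $\pi_0\Real(X)$ when $d\leq2$, or when $d=3$ and $b_1(X)>0$.
\end{rem}

\noindent\textit{Organization}: Section 1 fixes the Frobenius prop and its realization spaces. In Section 2 we construct the resolution by graphs. Section 3 analyses the loop order filtration and proves Theorems \ref{thm:A} and \ref{thm:B}. Section 4 proves Theorem \ref{thm:C} and is independent of Sections 2 and 3. Section 5 contains the applications and examples.

\medskip
\noindent\textbf{Convention.} Complexes are $\Z$-graded cochain complexes over a field $\K$, which has characteristic zero except in Section 4. The Koszul sign rule is in force. An element of $P(m,n)$ has $m$ inputs and $n$ outputs. A cdga is a unital commutative dg algebra, and it is connected if it is non-negatively graded with $A^0=\K$. We write $\Omega_n$ for the polynomial forms on the $n$-simplex. All filtrations of complexes below are increasing, exhaustive and bounded below, so that their spectral sequences converge.

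\section{Frobenius props and realization spaces}

\subsection{The Frobenius prop}

Let $\Com$ be the prop of unital commutative algebras, with product $\mu$. The space $\Com(m,n)$ has a basis formed by the maps $\{1,\dots,m\}\to\{1,\dots,n\}$.

\begin{defn}
The prop $\Frob$ is obtained from $\Com$ by adjoining a counit $\eps$ of arity $(1,0)$ and degree $-d$, and a $(-1)^d$-symmetric copairing $c$ of arity $(0,2)$ and degree $d$. We put
\[
b=\eps\circ\mu,\qquad e=(b\otimes\id)\circ(\id\otimes c),
\]
and impose the relation $e=\id$.
\end{defn}

Its algebras are the finite dimensional cdgas with a non-degenerate trace of degree $-d$. With the coproduct $\Delta=(\mu\otimes\id)\circ(\id\otimes c)$, this is the usual prop of unital, counital, commutative and cocommutative Frobenius bialgebras of degree $d$, see \cite{Koc} and \cite[Section 5.1]{Yal}.

\subsection{Relative moduli spaces}

We use the model structure of \cite{Fre} on dg props. Let $E\to\Com$ be a cofibrant resolution of the unital commutative operad, regarded as a prop. Factor $E\to\Frob$ as a cofibration $E\to\Frob_\infty$ followed by an acyclic fibration.

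For a complex $B$, put $\End^q_B(m,n)=\Hom(B^{\otimes m},B^{\otimes n}\otimes\Omega_q)$. This is a simplicial resolution of the endomorphism prop $\End_B$, because $\K\to\Omega_q$ is a quasi-isomorphism and forms extend from the boundary of a simplex. Hence every cofibration of props induces a Kan fibration on $\Hom(-,\End_B^\bullet)$.

\begin{defn}[\cite{Yal}]\label{def:real}
For an $E$-algebra $(B,\psi)$, the relative moduli space $\Frob_\infty\{B,\psi\}$ is the fiber over $\psi$ of
\[
\Hom(\Frob_\infty,\End_B^\bullet)\longrightarrow\Hom(E,\End_B^\bullet).
\]
Each component determines a Frobenius structure on $H^*B$. We write $\Real(B,\eps)$ for the union of the components which induce a given counit $\eps$ on $H^*B$, and we put $\Real(X)=\Real(C^*(X;\K),\langle-,[X]\rangle)$.
\end{defn}

The space $\Frob_\infty\{B,\psi\}$ is the derived mapping space from $\Frob$ to $\End_B$ under $E$.

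\begin{lem}\label{lem:strict}
(1) The homotopy type of $\Real(B,\eps)$ is invariant under weak equivalences of $E$-algebras which preserve $\eps$.

(2) Let $\Com\to Q\to\Frob$ be a factorization into a cofibration and a quasi-isomorphism. For every cdga $A$,
\[
\Frob_\infty\{A,\psi\}\simeq\Hom_{\Com}(Q,\End_A^\bullet),
\]
where the right hand side consists of morphisms under $\Com$.
\end{lem}

\begin{proof}
(1) For an acyclic fibration $B\to B'$, the endomorphism prop of this arrow maps to $\End_B$ and to $\End_{B'}$ by weak equivalences under $E$ \cite[Lemma 7.2]{Fre}. All $E$-algebras are fibrant, so any weak equivalence can be replaced by a span of acyclic fibrations.

(2) We may build $\Frob_\infty$ from $E$ by freely adjoining generators $V_1,V_2,\dots$, where $\partial V_i$ involves only $E$ and the $V_j$ with $j<i$. Let $Q'$ be its pushout along $E\to\Com$. Then $\Frob_\infty\{A,\psi\}=\Hom_{\Com}(Q',\End_A^\bullet)$. Two cofibrant resolutions of $\Frob$ under $\Com$ have equivalent mapping spaces \cite{Hir}. It is therefore enough to prove that $\Frob_\infty\to Q'$ is a quasi-isomorphism.

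Filter both sides by the sequence $(n_1,n_2,\dots)$ which counts the generators taken from each $V_i$. Order these finitely supported sequences by their last differing entry. This is a well-order, and the attaching differentials strictly decrease it.

An element of a free extension of an operad $O$ is a directed acyclic graph with generators at its vertices, in which each input of a vertex and each global output is fed by one operation of $O$. So each graded piece is a direct sum of coinvariants, under finite groups, of tensor products of components of $O$ and of the $V_i$. Such a construction preserves the quasi-isomorphism $E\to\Com$. We conclude by transfinite induction.
\end{proof}

The $E$-algebra $C^*(X;\K)$ is weakly equivalent to the minimal Sullivan model of $X$. We may therefore work with connected cdgas.

\section{A resolution of the Frobenius prop by graphs}

\subsection{The graph prop}

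A \emph{graph} of arity $(m,n)$ consists of the following data:
\begin{itemize}
\item a finite set $V$ of internal vertices, and $n$ numbered external vertices;
\item $m$ numbered legs, each attached to a vertex;
\item $\omega$-edges, which join two distinct internal vertices;
\item $c$-edges, which join two arbitrary and possibly equal vertices.
\end{itemize}
To fix degrees and signs, we record a graph by the position of its legs and by the monomial
\[
\prod_{v\in V}\eps_v\ \prod\omega_{uv}\ \prod c_{uv}.
\]
The symbols $\eps_v$, $\omega_{uv}$, $c_{uv}$ are graded commuting, of degrees $-d$, $d-1$, $d$. They satisfy $\omega_{uv}=(-1)^d\omega_{vu}$ and $c_{uv}=(-1)^dc_{vu}$. Let $G(m,n)$ be the span of the graphs of arity $(m,n)$, modulo renaming of internal vertices.

The horizontal product is disjoint union. The vertical composite merges the $i$th external vertex of one graph with the vertex carrying the $i$th leg of the next graph, and erases that leg. In both cases the monomials are multiplied. This makes $G$ a graded prop. The graphs without edges and without internal vertices form $\Com$.

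The differential acts on one $\omega$-edge at a time, by
\begin{equation}\label{eq:diff}
\partial\omega_{uv}=c_{uv}-\delta_{uv},\qquad \eps_u\delta_{uv}F=F|_{u=v}.
\end{equation}
The second formula says that $\delta_{uv}$, a symbol of degree $d$, contracts the edge. It is compatible with $\delta_{uv}=(-1)^d\delta_{vu}$ because $\eps_u\eps_v=(-1)^d\eps_v\eps_u$.

To check that this is a differential, first allow $\omega$-loops, with $\partial\omega_{vv}=c_{vv}$, and call the resulting prop $G^\diamond$. The operations on two distinct edges anticommute. For two parallel edges, the double contraction is zero in either order. Thus $\partial^2=0$ on $G^\diamond$. If $d$ is odd, then $\omega_{vv}=0$ and $G=G^\diamond$. If $d$ is even, then $\omega_{uv}^2=0$, so a contraction never creates an $\omega$-loop. In both cases $G$ is a dg sub-prop of $G^\diamond$.

For a connected graph $\Gamma$ with only internal vertices and $\omega$-edges, let $x_\Gamma\in G(|V|,0)$ be obtained by attaching one leg to each vertex. The graph with one vertex gives $\eps$. We write $c\in G(0,2)$ for a $c$-edge between two external vertices, and define $b$ and $e$ as before.

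As a graded prop, $G$ is obtained from $\Com$ by freely adjoining $c$ and the $x_\Gamma$, with their symmetries. Indeed, $c$ has no input and $x_\Gamma$ has no output. So every composite is uniquely a layer of copies of $c$, followed by a map of finite sets, followed by a layer of operations $x_\Gamma$, and this is the same as a graph. Since $\partial x_\Gamma$ involves only $c$ and graphs with fewer edges, the map $\Com\to G$ is a cofibration.

\begin{lem}\label{lem:G}
(1) The cohomology of $G(m,0)$ is spanned by the graphs whose only edges are $c$-loops.

(2) Precomposition with $e$ at any input is chain homotopic to the identity of $G(m,0)$.
\end{lem}

\begin{proof}
(1) Filter by the number of vertices. For a fixed vertex set, the graded differential is the Koszul differential $\omega_{uv}\mapsto c_{uv}$ for $u\neq v$. Its cohomology is the free algebra on the $c_{vv}$. Taking coinvariants under renaming is exact. Hence the graphs in the statement, which are cocycles, span a quasi-isomorphic subcomplex.

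(2) Suppose the leg is attached to $v$. Move it to a new internal vertex $w$, and multiply the monomial on the left by $\eps_w\omega_{wv}$. This operator anticommutes with the differential of all the old edges. The differential of the new edge gives $\eps_wc_{wv}$, which is precomposition with $e$, minus $\eps_w\delta_{wv}$, which is the identity.
\end{proof}

\subsection{Inverting the pairing}

Let $Q$ be obtained from $G$ by freely adjoining two operations $f$ and $h$ of arity $(1,1)$, of degrees $0$ and $-1$, with
\[
\partial f=0,\qquad\partial h=e\circ f-\id.
\]
Define $\rho:Q\to\Frob$ under $\Com$ by sending $\eps$ and $c$ to themselves, $f$ to $\id$, and $h$ and all other $x_\Gamma$ to zero. This is a chain map. If $\Gamma$ is a single edge, then $\partial x_\Gamma=b\circ(e\otimes\id)-b$ maps to zero. If $\Gamma$ has at least two edges, then every term of $\partial x_\Gamma$ still contains an $\omega$-edge.

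\begin{thm}\label{thm:res}
The map $\Com\to Q$ is a cofibration and $\rho:Q\to\Frob$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
The first assertion is clear from the construction. We prove the second in two steps.

\textit{First step: the inclusion $G(m,0)\to Q(m,0)$ is a quasi-isomorphism.}
An element of $Q(m,0)$ is a combination of graphs with additional vertices, which we call nodes. A node is marked $f$ or $h$. Legs and $c$-edges may be attached to it. It has one outgoing arrow, which ends at an internal vertex or at another node, and the arrows form no cycle. Call a node \emph{terminal} if its arrow ends at an internal vertex. If there is a node, then there is a terminal one.

Filter by the number $N$ of nodes. The piece $N=0$ is $G(m,0)$, so we must show that each graded piece with $N\geq1$ is acyclic. Its differential is the sum of \eqref{eq:diff} and of the substitutions $h\mapsto e\circ f$. Such a substitution redirects the arrow of the node to a new internal vertex, which is joined by a $c$-edge to the former end of the arrow. In particular the node becomes terminal. Filter again, by the number of non-terminal nodes. In the associated graded complex the substitution acts only on terminal nodes.

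This graded differential preserves the following data $U$: the set of nodes, the arrows between nodes, the marks of the non-terminal nodes, and the legs and $c$-edges attached to at least one node. Let $M_U$ be the set of loose ends of $U$. It consists of the arrows of the terminal nodes, the second ends of the $c$-edges with exactly one end on a node, and the legs not attached to a node. The rest of the graph is an element of $G(M_U,0)$, together with a mark for each terminal node.

The summand indexed by $U$ is therefore, up to a shift and a sign character, the coinvariants under the finite group $\mathrm{Aut}(U)$ of an iterated mapping cone. The cone is taken over the commuting endomorphisms of $G(M_U,0)$ given by precomposition with $e$ at the terminal nodes. There is at least one of these, and each is a quasi-isomorphism by Lemma \ref{lem:G}(2). So the summand is acyclic.

\textit{Second step.} We work in the graded prop $H^*Q$. Lemma \ref{lem:G}(2) gives $b\circ(e\otimes\id)=b$, and hence $e\circ e=e$. Since $e\circ f=\id$, we get
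\[
e=e\circ e\circ f=e\circ f=\id.
\]
So there is a morphism $\sigma:\Frob\to H^*Q$ which sends the generators to their classes, and $H^*(\rho)\circ\sigma=\id$. By the first step and Lemma \ref{lem:G}(1), $\sigma$ is surjective in arities $(m,0)$.

Now let $\phi\in H^*Q(m,n)$. Pairing each output with a new input by $b$ gives an element of $H^*Q(m+n,0)$. Composing this element with $n$ copies of $c$ gives back $\pm e^{\otimes n}\circ\phi=\pm\phi$. Thus $\sigma$ is surjective in all arities, and $H^*(\rho)$ is an isomorphism.
\end{proof}

\subsection{Partition functions}

Let $A$ be a cdga. Let $W$ be the span of the connected graphs with only internal vertices and $\omega$-edges, in which each vertex $v$ carries a label $a_v\in A$. Such a labelled graph is multilinear in its labels and has degree
\begin{equation}\label{eq:deg}
\sum_v|a_v|+(d-1)\,\#\{\text{edges}\}-d\,\#\{\text{vertices}\}.
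\end{equation}
A $q$-simplex of $\Hom_{\Com}(G,\End_A^\bullet)$ is a pair $(c,Z)$. Here $c\in A\otimes A\otimes\Omega_q$ is a $(-1)^d$-symmetric cocycle of degree $d$, and $Z:W\to\Omega_q$ is a map of degree zero such that
\begin{equation}\label{eq:stokes}
d_\Omega Z(\Gamma)=Z(d_A\Gamma)+\sum_{\alpha}\pm\bigl(Z(\Gamma\setminus\alpha)-Z(\Gamma/\alpha)\bigr).
\end{equation}
The sum runs over the edges, with the signs of \eqref{eq:diff}. The contraction $\Gamma/\alpha$ multiplies the labels at the ends of $\alpha$. The deletion $\Gamma\setminus\alpha$ multiplies these two labels by the two tensor factors of $c$. On a disconnected graph, $Z$ is the product of its values on the components. Following \cite{CW}, we call $(c,Z)$ a \emph{partition function}.

From now on $A$ is connected and $H=H^*A$ is a Poincar\'e duality algebra of dimension $d\geq1$. We fix a chain map $\eps:A\to\K$ of degree $-d$ which represents the orientation. Let $T$ be the space of partition functions whose restriction to the graphs with one vertex is $\eps$.

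\begin{cor}\label{cor:part}
There is an equivalence $\Real(A,\eps)\simeq T$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:strict} and Theorem \ref{thm:res} we may use $Q$. Consider a partition function whose trace is non-degenerate on $H$. The equation for a single edge gives $b(e(-),-)=b$ on $H$, so $e$ induces the identity of $H$. The space of extensions $(f,h)$ is the homotopy fiber over $\id$ of the quasi-isomorphism $e\circ-$ of $\Hom(A,A)$. It is therefore contractible. Finally, the space of traces has homotopy groups $(H^{d+k})^\vee=0$ for $k\geq1$. So fixing $\eps$ strictly does not change the homotopy type.
\end{proof}

\section{The loop order filtration}

The \emph{loop order} of a connected graph is its first Betti number. Let $W_g\subset W$ be spanned by the graphs of loop order $g$. The right hand side of \eqref{eq:stokes} does not increase the loop order. Let $T_g$ be defined like $T$, using only the graphs of loop order at most $g$. Then $T$ is the limit of a tower of Kan fibrations
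\[
\cdots\to T_2\to T_1\to T_0.
\]

\subsection{Trees}

A \emph{leaf} is a vertex of valence one. An edge is \emph{inner} if neither of its ends is a leaf. Let $L$ be spanned by the $H$-labelled connected graphs which have a leaf and are not a single edge. We give it the differential which contracts inner edges.

\begin{lem}\label{lem:leaf}
The complex $L$ is acyclic.
\end{lem}

\begin{proof}
The differential preserves the set of leaves. For a leaf $t$, let $s_t$ subdivide the edge at $t$ by a new vertex labelled $1$. This creates exactly one new inner edge, and contracting it returns the original graph. All other contractions anticommute with $s_t$. With the appropriate sign, $s=\sum_ts_t$ therefore satisfies $\partial s+s\partial=\ell\cdot\id$ on graphs with $\ell$ leaves, and $\ell\geq1$.
\end{proof}

The complex $L$ arises as follows. In \eqref{eq:stokes}, deleting the edge at a leaf labelled $a$ and evaluating the isolated vertex by $\eps$ multiplies the neighbouring label by $e(a)$. Contracting that edge multiplies it by $a$. Since $e$ induces the identity of $H$, \emph{these two terms cancel when the labels are cohomology classes}.

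\begin{prop}\label{prop:trees}
The space $T_0$ is contractible.
\end{prop}

\begin{proof}
Consider first the space of pairs formed by $c$ and the values of $Z$ on a single edge. It is the homotopy fiber over $b$ of the chain map
\[
c\longmapsto\Bigl((a,a')\mapsto\textstyle\sum\pm\eps(ac')\,\eps(c''a')\Bigr),\qquad c=\textstyle\sum c'\otimes c'',
\]
from $(-1)^d$-symmetric tensors to symmetric bilinear forms. This map is a quasi-isomorphism by Poincar\'e duality, so the space of pairs is contractible.

Fix a vertex of it. The fiber of $T_0$ over this vertex is $\Hom_{\mathrm{cdga}}(S,\Omega_\bullet)$. Here $S$ is the free graded commutative algebra on the labelled trees with at least three vertices. Its differential is given by \eqref{eq:stokes}, with smaller trees replaced by their fixed values. It is a cofibrant $\Z$-graded cdga \cite{Hin}, so it suffices to prove that $\K\to S$ is a quasi-isomorphism.

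Give a tree with $n$ vertices the weight $n-2$, and filter $S$ by total weight. Only $d_A$ preserves the weight. The first page of the spectral sequence is thus $\Sym(L_0)$, where $L_0\subset L$ is the summand spanned by trees.

The terms which lower the weight by exactly one are the contractions and the deletions of leaves. Indeed, deleting an inner edge lowers it by two. By the cancellation above, the differential of the first page is, up to sign, that of $L_0$, plus a constant term on the trees with three vertices. The constant term lowers the word length in $\Sym(L_0)$. Filtering by word length and applying Lemma \ref{lem:leaf}, we find that the second page is $\K$.
\end{proof}

\subsection{The layers}

For $g\geq1$, let $C_g(A)\subset W_g$ be spanned by the graphs without leaves. Its differential consists of $d_A$ and the edge contractions.

\begin{prop}\label{prop:layer}
The fiber of $T_g\to T_{g-1}$ over a vertex is non-empty if and only if a certain element of $H^{-1}(C_g(A))^\vee$ vanishes. In that case it is a torsor under a simplicial vector space whose $k$th homotopy group is $H^k(C_g(A))^\vee$.
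\end{prop}

\begin{proof}
Consider \eqref{eq:stokes} for $\Gamma\in W_g$. The unknown values occur in $d_A$, in the contractions, and in the deletions of an edge which cuts off a tree. In the last case the tree is evaluated by the given $Z$. These terms define a differential $D$ on $W_g$. All other terms involve only graphs of smaller loop order. They define a linear form $\kappa$ on the degree $-1$ part of $W_g$. The identities $D^2=0$ and $\kappa D=0$ follow from $\partial^2=0$.

The fiber is the space of solutions of $d_\Omega Z=ZD+\kappa$. It is non-empty if and only if $\kappa$ vanishes on cocycles. It is then a torsor under the simplicial vector space of chain maps $W_g\to\Omega_\bullet$, whose homotopy groups are $H^k(W_g)^\vee$.

In a graph without leaves no edge cuts off a tree. So $C_g(A)$ is a subcomplex of $(W_g,D)$. Filter the quotient by the number of vertices. The first page is spanned by the $H$-labelled graphs of loop order $g$ which have a leaf. Its differential consists of the contractions and the deletions of leaves, hence is that of $L$ up to sign. By Lemma \ref{lem:leaf} the quotient is acyclic.
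\end{proof}

Let $C_g^\diamond(A)$ be defined like $C_g(A)$, with loops allowed and never contracted. The two complexes agree for $d$ odd. For $d$ even, contractions neither create nor destroy loops. So $C_g(A)$ is always a direct summand of $C_g^\diamond(A)$.

\begin{prop}\label{prop:bound}
For $d\geq3$ and $g\geq2$, we have $H^k(C_g(A))=0$ for $k<(d-3)(g-1)$.
\end{prop}

\begin{proof}
It suffices to treat $C_g^\diamond(A)$. Erasing the bivalent vertices of a graph leaves its \emph{core} $\gamma$, whose vertices have valence at least three. Filter by the number $n$ of vertices of the core. The graded differential consists of $d_A$ and the contractions of the edges which meet a bivalent vertex.

For a fixed core, it is the differential of a multisimplicial complex, with one bar construction for each edge of $\gamma$. The degeneracies insert bivalent vertices labelled $1$. The graded piece is obtained by taking coinvariants under the finite group $\mathrm{Aut}(\gamma)$. By the normalization theorem we may assume that all bivalent vertices have labels of positive degree.

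By \eqref{eq:deg}, a bivalent vertex labelled $a$ then adds $|a|-1\geq0$ to the degree. The core has $n+g-1$ edges, and $n\leq2g-2$. So the degree is at least
\[
(d-1)(n+g-1)-dn=(d-1)(g-1)-n\geq(d-3)(g-1).\qedhere
\]
\end{proof}

Graphs of loop order one without leaves are polygons. Let $\bar A=A^{>0}$, and let
\[
\Cyc=\bigoplus_{j\geq1}\bigl(\bar A[1]^{\otimes j}\bigr)_{\Z/j}
\]
be the complex of cyclic words, with $d_A$ and the Hochschild differential. It is concentrated in degrees $\geq0$. The antipode $\iota(a_1\cdots a_j)=\pm(-1)^ja_j\cdots a_1$, where $\pm$ is the Koszul sign, is an involution of $\Cyc$. We write $\Cyc^\pm$ for its eigenspaces.

\begin{prop}\label{prop:oneloop}
We have $H^{-1}(C_1(A))=0$. For $k\geq0$,
\[
\begin{aligned}
H^k(C_1(A))&\cong H^k(\Cyc^+)&&\text{for $d$ odd},\\
H^k(C_1(A))\oplus H^{k+1}&\cong H^k(\Cyc^-)&&\text{for $d$ even}.
\end{aligned}
\]
The summand $H^{k+1}$ comes from the words of length one.
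\end{prop}

\begin{proof}
Write a labelled $j$-gon as $\prod_i(\eps_ia_i\omega_{i,i+1})$. The $i$th factor has degree $|a_i|-1$. So a rotation acts by the Koszul sign of $A[1]^{\otimes j}$, and the contractions give the Hochschild differential.

A reflection reverses the order of the factors, reverses the $j$ edges, and shifts the $j$ symbols $\omega$ cyclically by one place. Apart from the Koszul sign, it therefore contributes
\[
(-1)^{dj}(-1)^{(d-1)(j-1)}=(-1)^{d+1}(-1)^j.
\]
Thus $C_1^\diamond(A)$ is the $(-1)^{d+1}$-eigenspace of $\iota$ on the shifted Connes complex of $A$.

Since $A=\K\oplus\bar A$, the inclusion into this Connes complex of the sum of those of $\K$ and of $\bar A$ is a quasi-isomorphism \cite[Sections 2.2 and 5.3]{Lod}. The complex of $\bar A$ is $\Cyc$. The complex of $\K$ has one generator in degree $-j$ for each odd $j$.

To pass to $C_1(A)$ we remove the words of length one. They are absent for $d$ odd and form a direct summand for $d$ even. What is left of the complex of $\K$ lies in degrees $\leq-3$, and the result follows.
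\end{proof}

\subsection{Components and homotopy groups}\label{sec:proofs}

We use repeatedly that the limit of a tower of fibrations with $n$-connected fibers, starting from a point, is $n$-connected.

\begin{thm}\label{thm:alg}
Let $A$ be a connected cdga whose cohomology is a Poincar\'e duality algebra of dimension $d\geq3$, with orientation $\eps$. Then $\Real(A,\eps)$ is not empty, and $\pi_0\Real(A,\eps)$ surjects onto an affine space over $H^0(C_1(A))^\vee$. If $d\geq4$, this surjection is a bijection, and
\[
\pi_k\Real(A,\eps)\cong H^k(C_1(A))^\vee\qquad\text{for }1\leq k\leq d-4.
\]
\end{thm}

\begin{proof}
By Propositions \ref{prop:bound} and \ref{prop:oneloop}, all the obstruction groups of Proposition \ref{prop:layer} vanish. So every vertex of $T_g$ lifts to $T$. By Proposition \ref{prop:trees}, $T_1$ is equivalent to a torsor under a simplicial vector space with homotopy groups $H^k(C_1(A))^\vee$. If $d\geq4$, the fibers of $T_g\to T_{g-1}$ are $(d-4)$-connected for $g\geq2$. Hence so are the fibers of $T\to T_1$. We conclude by Corollary \ref{cor:part}.
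\end{proof}

For the rest of this section $A$ is the minimal model of $X$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (1) is contained in Theorem \ref{thm:alg}.

(2) By Chen's theorem \cite{Che,Hai}, the degree zero cohomology of the bar construction of $A$ is the Hopf algebra of polynomial functions on $\pi_1X$. The norm map identifies cyclic words with cyclically invariant tensors, and carries the Hochschild differential to the bar differential. Both complexes start in degree zero. So $H^0(\Cyc)$ is the space of cocommutative elements of this Hopf algebra with zero counit. These are the polynomial class functions vanishing at $1$.

The involution $\iota$ is induced by inversion, and the cocycles of length one are the homomorphisms. Proposition \ref{prop:oneloop} now gives $H^0(C_1(A))\cong\Cl_d(\pi_1X)$, and we apply Theorem \ref{thm:alg}.

(3) Here $A=\Lambda(y)$ with $|y|=3$, and $A$ is a strict Frobenius algebra. Take the vertex of $T_0$ given by the exact copairing $c=\pm(y\otimes1-1\otimes y)$ and by $Z=0$ on all trees with an edge. We replace each $T_g$ by its fiber over this vertex.

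Now $e=\id$ holds strictly, so the two terms of \eqref{eq:stokes} at a leaf cancel. Every other deletion either vanishes or introduces a label $y$. Let $U_g\subset W_g$ be spanned by the graphs with all labels equal to $1$, with the differential which contracts inner edges. Extending by zero on the graphs with a label $y$, we obtain a map of towers
\[
P_g=\prod_{1\leq j\leq g}\Hom_{\mathrm{Ch}}(U_j,\Omega_\bullet)\longrightarrow T_g.
\]
On the fibers it is induced by the projection $W_g\to U_g$.

The complex $(W_g,D)$ splits according to the number of labels $y$, and the proofs of Propositions \ref{prop:layer}, \ref{prop:bound} and \ref{prop:oneloop} respect this splitting. In the normalized complexes, a label $y$ adds $2$ to the degree at a bivalent vertex and $3$ at a vertex of the core. So the summands with a label $y$ have no cohomology in degrees $\leq1$.

The maps between the fibers of the two towers are therefore bijective on $\pi_0$ and $\pi_1$, and have non-empty connected homotopy fibers. It follows that each homotopy fiber of $\lim P_g\to T$ is the homotopy limit of a tower with non-empty connected fibers. Hence
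\[
\pi_0T\cong\prod_{g\geq1}H^0(U_g)^\vee .
\]

The factor $g=1$ vanishes by the proof of Proposition \ref{prop:oneloop}. For $g\geq2$, Lemma \ref{lem:leaf} and normalization identify $H^*(U_g)$ with the cohomology of the complex of graphs with all valences at least three. This complex starts in degree zero with the trivalent graphs. In degree one it has the graphs with one vertex of valence four. For odd $d$ our sign convention is equivalent to the one given by cyclic orders \cite{CV}, and the transpose of the contraction is the IHX relation. So $H^0(U_g)^\vee\cong\mathcal{A}_g$.

(4) If $b_1(X)=0$, every polynomial function on $\pi_1X$ is constant, and $\Cl_d(\pi_1X)=0$. If $b_1(X)>0$, choose a non-zero homomorphism $t:\pi_1X\to\K$. The powers $t^j$ with $j\geq2$ and $j\equiv d+1\pmod 2$ are linearly independent in $\Cl_d(\pi_1X)$. The identification $H^0(C_1(A))\cong\Cl_d(\pi_1X)$ holds for $d=3$ as well, so Theorem \ref{thm:alg} gives infinitely many components for all $d\geq3$. The remaining case follows from (3), because $\mathcal{A}_2$ is the line spanned by the theta graph.
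\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) Let $Z$ be a vertex of $T$, and put $W_{\geq1}=\bigoplus_{g\geq1}W_g$. By Proposition \ref{prop:trees}, $T$ is equivalent to its fiber over the image of $Z$ in $T_0$. This fiber is $\Hom_{\mathrm{cdga}}(\Sym W_{\geq1},\Omega_\bullet)$, where the differential of $\Sym W_{\geq1}$ is given by \eqref{eq:stokes} with trees replaced by their values. This cdga is cofibrant, and $Z$ is an augmentation of it.

We define $\partial_Z$ as the differential induced on indecomposables. Explicitly, one discards the constant terms, and replaces each product $\Gamma_1\Gamma_2$ by $Z(\Gamma_1)\Gamma_2+\Gamma_1Z(\Gamma_2)$. The forms on a $k$-sphere are quasi-isomorphic to the square zero extension $\K\oplus\K[-k]$. So $\pi_k(T,Z)$ is the set of homotopy classes of augmented maps to this extension, which is $H^k(W_{\geq1},\partial_Z)^\vee$, as in \cite[Section 8]{BG}.

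(2) For $X$ simply connected, Jones's theorem \cite{Jon} gives $H^k(\Cyc)\cong H^k_{S^1}(LX,*;\K)$. By its $O(2)$-equivariant form \cite{Ung}, the antipode corresponds to loop reversal. Apply Proposition \ref{prop:oneloop} and Theorem \ref{thm:alg}.

(3) The ideal $\bar A$ starts in degree $r+1$, so words of length at least two have degree at least $2r$. Hence $H^k(C_1(A))=0$ for $0\leq k<2r$, and we apply Theorem \ref{thm:alg}.
\end{proof}

\begin{rem}
The same proofs apply to the involutive prop $\Frob/(\mu\circ c)$, with $G^\diamond$ in place of $G$. In Lemma \ref{lem:G}(1) the $c$-loops disappear as well, and the layers become $C_g^\diamond(A)$. Nothing changes for $d$ odd. For even $d\geq4$, the group $H^{-1}(C_1^\diamond(A))$ is spanned by the loop labelled $1$, on which $\kappa$ takes the value $\eps\mu c=\chi(X)$. So an involutive realization exists if and only if $\chi(X)=0$. Its classes then form an affine space over $\Cl_d(\pi_1X)^\vee\oplus H_1(X;\K)$.
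\end{rem}

\section{The case of positive characteristic}

In this section $\K$ is a field of characteristic $p>0$, and $R=\K$. We also allow $R=\Z$, with $\K=\mathbb{F}_p$.

The model structure on all props is not available here, so we prove a statement which covers every resolution. Let $F$ be the prop $\Frob$ over $R$, or the prop of commutative and cocommutative Frobenius bialgebras of degree $d$ without unit and counit. Let $P\to F$ be any surjective quasi-isomorphism of dg props. Let $E$ be a $\Sigma$-free resolution of the commutative operad in positive arities, with a morphism $E\to P$ lifting the canonical morphism to $F$.

\begin{thm}\label{thm:nogo}
Let $X$ be a Poincar\'e duality space of dimension $d>0$ over $\K$. No $P$-algebra structure on $C^*(X;R)$ has both of the following properties:
\begin{itemize}
\item[(a)] its underlying $E$-algebra is weakly equivalent to the standard one;
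\item[(b)] the induced coproduct is non-zero on $H^d(X;\K)$.
\end{itemize}
\end{thm}

If $F=\Frob$, then (b) follows from the counit axiom. So this implies Theorem \ref{thm:C}. Without a counit, (b) holds for any structure which induces the coproduct of Poincar\'e duality.

\begin{proof}
Suppose such a structure exists. Put $C=C^*(X;R)\otimes_R\K$ and $H=H^*C$. We construct a family of operations on $H$, show that they vanish, and then show that one of them does not.

\textit{The operations.} Let $N'$ and $N$ be the standard free resolutions of $R$ as a right and as a left $\Z/p$-module, placed in non-positive degrees. The iterated product $\mu_p\in F(p,1)$ and the iterated coproduct $\Delta_p\in F(1,p)$ are invariant under $\Z/p$. We can therefore choose equivariant chain maps
\[
m:N'\to E(p)\to P(p,1),\qquad n:N\to P(1,p),
\]
which lift the augmentations multiplied by $\mu_p$ and by $\Delta_p$. Their composite is a chain map
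\[
\theta:N'\otimes_{\Z/p}N\to P(1,1).
\]
Its image in $F(1,1)$ is the augmentation multiplied by $\mu_p\circ\Delta_p$, an operation of genus $p-1$.

The source of $\theta$ is a bounded above complex of free $R$-modules, and the kernel of $P(1,1)\to F(1,1)$ is acyclic. So $\theta$ is homotopic to the augmentation multiplied by a cocycle. It follows that
\begin{equation}\label{eq:zero}
\theta(\zeta)\text{ acts as zero on $H$ for all }\zeta\in H_i(\Z/p;\K)\text{ with }i>0.
\end{equation}

\textit{Steenrod operations.} Let $w_j$ be the standard generator of $H_j(\Z/p;\K)$, and put $D_j(y)=m(w_j\otimes y^{\otimes p})$ for $y\in H$. These operations are invariant under weak equivalences of $E$-algebras. For a class $y\in H^q(X;\mathbb{F}_p)$ and the standard structure, one has \cite{May}
\begin{equation}\label{eq:steenrod}
D_j(y)=0\ \text{ for }j>(p-1)q,\qquad D_{(p-1)q}(y)\in\mathbb{F}_p^\times\cdot y.
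\end{equation}
These formulas say that the negative Steenrod operations vanish and that $P^0=\id$. By (a), the space $H$ has a homogeneous basis $Y$ whose elements satisfy \eqref{eq:steenrod}. Let $x\in Y$ be the element of degree $d$.

\textit{Evaluation on the top class.} Choosing cocycle representatives gives an equivariant quasi-isomorphism $H^{\otimes p}\to C^{\otimes p}$. Evaluating $n$ on $x$ gives an equivariant chain map $N\to C^{\otimes p}$ of degree $pd$. Up to equivariant homotopy, it lifts to a map $\phi:N\to H^{\otimes p}$.

As a $\Z/p$-module, $H^{\otimes p}$ is the sum of the trivial modules $\K y^{\otimes p}$, for $y\in Y$, and of a free module. The free module is zero in degree $pd$ and has no higher group cohomology. So the corresponding component of $\phi$ is null-homotopic. The other components are classes
\[
\phi_y\in H^{p(d-|y|)}(\Z/p;\K).
\]
The class $\phi_x$ is the coefficient of $x^{\otimes p}$ in $\Delta_p(x)$, which is non-zero by (b).

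Let $q$ be the smallest degree of an element $y\in Y$ with $\phi_y\neq0$. Put $i=pd-q$, which is positive, and take $\zeta=w_i$. Then
\[
\theta(\zeta)(x)=\sum_{y\in Y,\ |y|\geq q}\pm\,m\bigl((\zeta\cap\phi_y)\otimes y^{\otimes p}\bigr),\qquad \zeta\cap\phi_y\in H_{p|y|-q}(\Z/p;\K).
\]
If $|y|>q$, then $p|y|-q>(p-1)|y|$, and the term vanishes by \eqref{eq:steenrod}.

Suppose $|y|=q$ and $\phi_y\neq0$. The cap product $\zeta\cap\phi_y$ is dual to the cup product of $\phi_y$ with a generator of $H^{(p-1)q}(\Z/p;\K)$. This cup product is non-zero, because either $p=2$ or $(p-1)q$ is even. By \eqref{eq:steenrod}, the term is a non-zero multiple of $y$.

The elements $y$ are linearly independent, so $\theta(\zeta)(x)\neq0$. This contradicts \eqref{eq:zero}.
\end{proof}

\section{Applications to manifolds}

We return to characteristic zero.

\subsection{Classification and pseudoisotopies}

The first corollary computes the set of components asked for in \cite[Section 2.3]{Yal}, for the Frobenius prop and simply connected cohomology.

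\begin{cor}\label{cor:class}
Let $d\geq4$. Consider the $\Frob_\infty$-algebras with $H^{<0}=0$, $H^0=\K$ and $H^1=0$. Two of them are weakly equivalent if and only if their underlying $E$-algebras are connected by a zigzag of weak equivalences which preserves the counit on cohomology. Each of them is weakly equivalent to a strict Frobenius algebra.
\end{cor}

\begin{proof}
The underlying $E$-algebra has a cdga model $A$ with $A^0=\K$ and $A^1=0$. By \cite[Theorem 4.2]{Yal}, the homotopy fiber over $A$ of the forgetful map between classification spaces is $\Frob_\infty\{A,\psi\}$. We have $H^0(C_1(A))=0$, so by Theorem \ref{thm:alg} the components of this fiber are the orientations of $H^*A$. The fundamental group of the base acts on them through its action on $H^dA$. This proves the first assertion. By \cite{LS}, the oriented cdga $A$ is weakly equivalent to a strict Frobenius algebra, which gives the second.
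\end{proof}

Let $\mathcal{P}(M)$ be the stable pseudoisotopy space of a smooth manifold $M$. We write $\pi_i^{\pm}\mathcal{P}(M)$ for the eigenspaces of the standard involution on its rational homotopy groups, with the conventions of \cite{BFJ}.

\begin{cor}
Let $M$ be a closed simply connected smooth $d$-manifold, let $\K=\Q$, and let $1\leq k\leq d-4$. Then
\[
\dim\pi_k\Real(M)=
\begin{cases}
\dim\pi^-_{k-1}\mathcal{P}(M)&\text{for $d$ even},\\
\dim\pi^+_{k-1}\mathcal{P}(M)-\beta_k&\text{for $d$ odd},
\end{cases}
\]
where $\beta_k=1$ if $4$ divides $k$, and $\beta_k=0$ otherwise.
\end{cor}

\begin{proof}
By \cite[Theorem 1.1]{BFJ}, we have $\dim\pi^+_{k-1}\mathcal{P}(M)=\beta_k+\dim H_k^+$ and $\dim\pi^-_{k-1}\mathcal{P}(M)=\dim H_k^--\dim H_{k+1}(M;\Q)$. Compare with Theorem \ref{thm:B}(2).
\end{proof}

\subsection{Examples}

\begin{example}
The spaces $\Real(S^n)$ for $n\geq4$, $\Real(\mathbb{C}P^n)$ for $n\geq2$, and $\Real(\mathbb{C}P^2\sharp\,\mathbb{C}P^2)$ are connected. The first one is $(n-4)$-connected. The infinite families of components found for these manifolds in \cite[Section 5]{Yal}, for a variant of the prop, come from linear changes of coordinates which move the cup product. They do not occur once the $E_\infty$-structure is fixed.
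\end{example}

\begin{example}
For $S^3$, and for every rational homology $3$-sphere, the realizations are classified by $\prod_{g\geq2}\mathcal{A}_g$. This is the space in which the logarithm of the perturbative Chern--Simons invariant takes its values \cite{Kon}. The circle and the closed oriented surfaces are formal, so their realization spaces are non-empty by Lemma \ref{lem:strict}.
\end{example}

\begin{example}
Let $X=S^3\times S^{d-3}$ with $d\geq5$, and take its cohomology as a model. In degrees at most $d-3$, the only words of length at least two are the powers $y^j$ of the generator $y$ of $H^3(S^3)$. They are cocycles of degree $2j$, and $\iota$ acts on them by $(-1)^j$. Hence for $1\leq k\leq d-4$ we have $\pi_k\Real(X)=\K$ if $k=2j$ with $j\geq2$ and $j\equiv d+1\pmod 2$, and $\pi_k\Real(X)=0$ otherwise.
\end{example}

\begin{example}
Let $X$ be the torus of dimension $d\geq4$. The polynomial functions on $\Z^d$ are the polynomials in $d$ variables. So $\pi_0\Real(X)$ is an affine space over the formal power series in $d$ variables whose terms have degree at least two and congruent to $d+1$ modulo $2$.

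For $\K=\Q$ this set is uncountable, whereas the group $GL_d(\Q)$ of homotopy automorphisms of the Sullivan model is countable. By \cite[Theorem 4.2]{Yal}, there are uncountably many weak equivalence classes of homotopy Frobenius algebras with the rational homotopy type of $X$. Strict Frobenius algebras are finite dimensional, so only countably many of these classes have a strict representative. Both assertions of Corollary \ref{cor:class} therefore fail without the hypothesis $H^1=0$.
\end{example}

\end{document}
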